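\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\setlist[itemize]{leftmargin=1.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\nb}{\nabla}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\calL}{\mathcal L}
\newcommand{\calK}{\mathcal K}
\newcommand{\calX}{\mathcal X}
\newcommand{\calF}{\mathcal F}
\newcommand{\calR}{\mathcal R}
\newcommand{\calB}{\mathcal B}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfB}{\mathsf B}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}.}

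\begin{document}
\title{The Landau operator and the Coulomb logarithm\\ for a system of point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ point charges in $\R^3$ with the exact Coulomb repulsion, in contact with a heat bath. Their mean-field limit is the Vlasov--Riesz system at the Coulomb exponent, with a Fokker--Planck term. We determine the leading error in this limit. On every finite time interval, and without closeness to equilibrium, the one-particle law is $f+\frac{\log N}{N}g+o(\frac{\log N}{N})$ in the weak sense, where $g$ solves the linearized system with the Landau collision operator $Q(f,f)$ as its source. Thus the Landau operator and the Coulomb logarithm are obtained from the particle dynamics with no cutoff or screening. We also prove propagation of chaos in total variation at the rate $N^{-1+o(1)}$, whose exponent is optimal.
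\end{abstract}

\section{Introduction}
The \textit{Vlasov--Riesz} system for a density $f(t,x,v)$ on $\R^d\times\R^d$ is
\begin{equation}\tag{VR}\label{eq:VR}
\rd_t f+v\cdot\nb_xf+\nb\Phi\cdot\nb_vf=\sigma\nb_v\cdot(\nb_vf+vf),\qquad \Phi=\kappa(-\Delta)^{-\beta/2}\rho,\quad\rho=\int f\,dv .
\end{equation}
Choi and Jeong \cite{CJ} constructed local solutions for very singular interactions and proved blow-up for attractive ones. Here we ask how accurately \eqref{eq:VR} describes the particles that it models. The system ignores collisions, and their effect grows with the singularity of the kernel. At the Manev exponent $\beta=1$, scaling arguments place them at leading order \cite{BDIV}.

We treat the case of main physical interest, the repulsive Coulomb interaction: $d=3$, $\beta=2$, $\kappa=-4\pi$, with a fixed $\sigma>0$. The force field is then $E=K\star\rho$, where $K(x)=x/|x|^3$. The particles $Z_i=(X_i,V_i)$ obey
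\begin{equation}\label{eq:particles}
dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\,dt-\sigma V_i\,dt+\sqrt{2\sigma}\,dB_i,\qquad 1\le i\le N.
\end{equation}
The $B_i$ are independent Brownian motions, and the $Z_i(0)$ are independent with law $f_0$. The energy is a Lyapunov function, so the solution is global and no two particles meet. We denote by $F_{N,k}(t)$ the law of $(Z_1,\dots,Z_k)(t)$.

In 1936 Landau \cite{Landau} argued that collisions between charges are described by the operator
\begin{equation}\label{eq:Q}
Q(f,f)=2\pi\,\nb_v\cdot\int\frac{\Pi(v-w)}{|v-w|}\big(f(x,w)\nb_vf(x,v)-f(x,v)\nb_wf(x,w)\big)\,dw,\qquad\Pi(u)=I-\frac{u\otimes u}{|u|^2},
\end{equation}
multiplied by a logarithmically divergent integral over impact parameters. That integral is cut off by hand at the screening length and at the distance of closest approach. In the units of \eqref{eq:particles} these lengths are of order $1$ and $1/N$, so the predicted collision term is $\frac{\log N}{N}Q(f,f)$.

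\subsection{Main Results}
We prove this prediction to first order, on every finite time interval. Write $z=(x,v)$.

\begin{definition}
A probability density $f$ solving \eqref{eq:VR} on $[0,T]$ is \emph{regular} if, for some $C,c>0$,
\begin{equation}\label{eq:reg}
|\nb_z^jf(t,z)|\le Ce^{-c(|x|+|v|^2)},\qquad 0\le j\le4,\quad 0\le t\le T.
\end{equation}
\end{definition}

Every probability density $f_0\in C_c^\infty$ generates a solution that is regular for all $T$. Indeed, Bouchut \cite{Bou} gives a global solution with bounded field. Then \eqref{eq:reg} follows in the usual way, by differentiating the equation and comparing with the weight of Section \ref{subsec:linear}.

\subsubsection{Size of the error}
For the three-dimensional Coulomb force, the mean-field limit was long known only with an $N$-dependent cutoff; see \cite{LP,CCS}. Bresch, Jabin and Soler \cite{BJS} showed that diffusion in velocity controls weighted $L^q$ norms of the marginals. Building on this, Feng and Wang \cite{FW} removed the cutoff for short times. Jiang and Wu obtained the rate $N^{-1/3+}$ for short times \cite{JW1}, and a rate $N^{-\gamma_T}$ on $[0,T]$, with $\gamma_T$ exponentially small in $T$ \cite{JW2}. The duality method \cite{BDJ,DJ,NN} allows zero or vanishing noise, but in three dimensions it stops short of the Coulomb singularity.

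Our first result gives the optimal exponent for all times.

\begin{theorem}\label{thm:size}
Let $\sigma>0$ and let $f$ be a regular solution on $[0,T]$. For every fixed $k$,
\[
\sup_{t\le T}\nrm{F_{N,k}-f^{\otimes k}}_{L^1}\le N^{-1+o(1)},\qquad\sup_{t\le T}\nrm{F_{N,k}-F_{N,1}^{\otimes k}}_{L^1}\le\frac{C_k}{N}.
\]
\end{theorem}

The proof rests on a hierarchy for the centered marginals $G_m=\E\bigotimes_{i\le m}(\delta_{Z_i}-f)$. A Morawetz estimate controls each level by the next one, with a loss $N^{o(1)}$ that comes from the critical singularity. This loss allows only a bounded number of levels. We close the hierarchy at a high level by a separate large deviation argument, which gives $\nrm{G_m}_{L^1}\le C_mN^{-m/200}$.

\subsubsection{The collisional correction}
Rigorous results on corrections to the Vlasov equation have concerned bounded forces. See \cite{PPS,Due,HR} for the size of correlations, and \cite{DSR,Due} for the Lenard--Balescu correction. The Landau operator has been obtained from the Boltzmann equation in the grazing limit \cite{AV}, and at the level of consistency from particles with a smooth potential \cite{BPS}. To our knowledge, it has not been derived from the dynamics of $N$ interacting point charges.

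Let $g$ solve the linearization of \eqref{eq:VR} about $f$, with the source \eqref{eq:Q}:
\begin{equation}\label{eq:g}
\rd_tg+v\cdot\nb_xg+E\cdot\nb_vg+\Big(K\star\int g\,dv\Big)\cdot\nb_vf=\sigma\nb_v\cdot(\nb_vg+vg)+Q(f,f),\qquad g(0)=0.
\end{equation}

\begin{theorem}\label{thm:landau}
Let $\sigma>0$ and let $f$ be a regular solution on $[0,T]$. Then
\[
\lim_{N\to\infty}\ \sup_{t\le T}\ \sup_{\nrm{\psi}_{C^3_b}\le1}\ \bigg|\int\Big(\frac{N}{\log N}\big(F_{N,1}(t)-f(t)\big)-g(t)\Big)\psi\,dz\bigg|=0 .
\]
\end{theorem}

\begin{remark} Some comments are in order.
\begin{itemize}
\item The function $f+\frac{\log N}Ng$ is the first-order expansion of the Vlasov--Poisson--Landau--Fokker--Planck equation with collision frequency $\frac{\log N}{N}$. The constant $2\pi$ in \eqref{eq:Q} is Landau's, and it does not depend on $\sigma$. Each dyadic scale between $1/N$ and $1$ contributes the same amount, and the lower end $1/N$ is produced by the dynamics.
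\item If $Q(f_0,f_0)\not\equiv0$, then $g(t)\ne0$ for small $t>0$. The error in the mean-field limit is then at least $c\frac{\log N}{N}$, while the correlations are $O(\frac1N)$.
\item The proof needs a fixed $\sigma>0$ and the repulsive sign. It does not cover $\sigma=0$ or $\beta<2$. Nor does it reach the times $t\sim N/\log N$ on which collisions would have an effect of order one.
\item The energy weights of Section \ref{sec:apriori} are from \cite{BJS}. The conditioning of the data and the truncation of the far field follow \cite{JW1,JW2}, and the $\sqrt{\log N}$ Gr\"onwall argument is from \cite{LP}. Lemma \ref{lem:top} is related to \cite{JabW} and uses Jarzynski's identity \cite{Jar}. Centered marginals appear in \cite{PPS}. Morawetz multipliers were used for the dual hierarchy by Nam and Nguyen \cite{NN}, following \cite{LiP}.
\end{itemize}
\end{remark}

\section{A priori estimates}\label{sec:apriori}
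In this section we replace \eqref{eq:particles} by a truncated system, bound its marginals, and show that $G_m$ is very small for large $m$.

Throughout, $N$ is large. Constants may depend on $f,\sigma,T$ and on fixed integers, but not on $N$. A quantity is \emph{negligible}, written $\negl$, if it is $O(N^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} if its complement has negligible probability. We fix a smooth radial nonincreasing function $\chi$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$.

\subsection{The linear flow}\label{subsec:linear}
Let $\calL=v\cdot\nb_x+(E-\sigma v)\cdot\nb_v+\sigma\Delta_v$, so that $\rd_tf=\calL^*f$. Let $P_{s,t}$ be the transition operators of the diffusion generated by $\calL$, and put $\tau=t-s$. Differentiating the stochastic flow shows that $P_{s,t}$ is bounded on $C^3_b$, and that
\begin{equation}\label{eq:grad}
|\nb P_{s,t}\psi|\le CP_{s,t}|\nb\psi|,\qquad|\nb_vP_{s,t}\psi|\le C\tau P_{s,t}|\nb\psi|\quad\text{if }\psi=\psi(x).
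\end{equation}
We use two standard facts about kinetic diffusions. The first is the Bismut estimate \cite{GW},
\begin{equation}\label{eq:bismut}
\nrm{\nb_vP_{s,t}\psi}_{L^\infty}\le C\tau^{-1/2}\nrm{\psi}_{L^\infty}.
\end{equation}
The second is the Gaussian upper bound of \cite{DM}. As $E$ is bounded and Lipschitz, it implies that the position at time $t$, started from $(x,v)$ at time $s$, has density
\begin{equation}\label{eq:gauss}
p_{s,t}(x,v;x')\le C\tau^{-9/2}\exp\Big(-\frac{|x'-x-\sigma^{-1}(1-e^{-\sigma\tau})v|^2}{C\tau^3}\Big).
\end{equation}

Fix a small $\lambda_0\le1$, set $\lambda(t)=\lambda_0e^{-t}$, and let
\[
\omega(t,z)=\exp\big(C_1t-\lambda_0\brk{x}-\tfrac12\lambda(t)\brk{v}^2\big).
\]
Then $|\nb^jf|\le C\omega$ for $j\le4$. Since $\calL^*\omega\le C\brk v\omega$, for large $C_1$ we have $\rd_t\omega-\calL^*\omega\ge\frac\lambda4\brk{v}^2\omega$. In particular,
\begin{equation}\label{eq:contr}
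\nrm{P_{s,t}\psi}_{L^p(\omega(s))}\le\nrm{\psi}_{L^p(\omega(t))},\qquad p\ge1.
\end{equation}

Set $U=(\log N)^{3/5}$ and $\calB=\{|x|\le U^2,\ |v|\le U\}$. The box $\calB$ has volume $N^{o(1)}$, and $\int_{\calB^c}\omega$ is negligible. We call a function $h$ of $t$ and $m$ particles \emph{dominated} if
\[
|h|\le(C+e)\,\omega^{\otimes m},\qquad\text{where }\sup_t\nrm{e}_{L^p(\omega^{\otimes m})}\text{ is negligible for every }p<\infty .
\]
Since $|x|^{-2}\in L^{4/3}_{\rm loc}$, H\"older's inequality has two consequences that we use freely. Integrating out one variable against $|x_i-x_j|^{-2}$ preserves domination. Also, in integrals against $N^C(1+|x_i-x_j|^{-2})$, both the term $e$ and the region outside $\calB^m$ contribute negligibly.

\subsection{The truncated system}
Choose $\delta\le e^{-N}$ so small that, with probability at least $1-1/N$, all distances in \eqref{eq:particles} exceed $\delta$ on $[0,T]$. Let $K_\delta=(1-\chi(2x/\delta))K=-\nb W_\delta$, with $0\le W_\delta\le|x|^{-1}$. Put $r=N^{-1/10}$ and split the force into near and far parts:
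\[
W^n=\chi(x/r)W_\delta\ge0,\qquad K^n=-\nb W^n,\qquad K^f=K_\delta-K^n.
\]
Then $|K^n|\le C|x|^{-2}\mathbf 1_{|x|\le2r}$, $K^f(0)=0$ and $|\nb^jK^f|\le C(r+|x|)^{-2-j}$.

Let $\Omega_0$ be the event that, at time zero,
\[
\frac1N\sum_{j\ne i}|X_i-X_j|^{-1}\mathbf 1_{|X_i-X_j|\le2r}\le12\qquad\text{for all }i .
\]
The probability that some pair is closer than $1/N$ is $O(1/N)$. Given $X_i$, the terms from pairs at distance at least $1/N$ are independent, lie in $[0,1]$, and have total mean $O(r^2)$. By Chernoff's bound their sum exceeds $12$ with probability $O(r^{24})$. Hence $\PP(\Omega_0^c)\le C/N$.

Let $\mu_t=\frac1N\sum_i\delta_{Z_i(t)}$ and $\eps(t)=r(\log N)e^{Lt\sqrt{\log N}}$, where the constant $L$ is fixed below. Let $\mathsf b_t(x)$ be the projection of $K^f\star\mu_t(x)-E(t,x)$ onto the ball of radius $\eps(t)$. The \emph{truncated system} is \eqref{eq:particles} with the initial law conditioned on $\Omega_0$, and with the force on particle $i$ replaced by
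\[
a_i=E(t,X_i)+\mathsf b_t(X_i)+\frac1N\sum_{j\ne i}K^n(X_i-X_j).
\]
From now on $Z_i$, $\PP$ and $\E$ refer to this exchangeable system, and $F_k$ denotes its marginals.

For fixed $N$ the force is bounded and Lipschitz, and $F_N\le C_N\omega^{\otimes N}$ by the maximum principle. The energy identities below therefore concern linear kinetic Fokker--Planck equations with Lipschitz drift and $L^2$ fluxes. They are justified by the usual mollification \cite{DL}.

\begin{lemma}\label{lem:marg}
Let $q=\log^2N$ and $q'=q/(q-1)$.
\begin{itemize}
\item[(a)] For every fixed $k$, the marginal $F_k$ is dominated.
\item[(b)] Let $t\le T$, $\nrm{\psi}_{W^{1,\infty}}\le Cr^{-3}$ and $\varphi_s=P_{s,t}\psi$. With overwhelming probability, uniformly in $t$ and $\psi$,
\[
|\brk{\mu_t-f_t,\psi}|\le r+C\int_0^t\eps(s)\nrm{\nb_v\varphi_s}_{L^{q'}(\omega(s))}\,ds .
\]
\end{itemize}
For $N$ large depending on $L$, the constants do not depend on $L$.
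\end{lemma}

\begin{proof}
We may assume that $\psi$ is smooth. Let $|\theta|\le r^{-1}\log^2N$.

\step{Step I: A tilted hierarchy} For $0\le k\le N$ and $s\le t$, put
\[
\Xi_k=\exp\Big(\frac\theta N\sum_{j>k}\varphi_s(Z_j(s))\Big),\qquad\nu_k(s)\,dz_1\cdots dz_k=\E\big[\Xi_k;\ Z_1(s)\in dz_1,\dots,Z_k(s)\in dz_k\big].
\]
Leaving the first $k$ particles out of $\Xi_k$ keeps their mutual singular force out of the source term. Note that $\Xi_k\le2\Xi_{k+1}$. Write $K^n_{ij}=K^n(x_i-x_j)$ and
\[
\mathcal A_k=\sum_{i\le k}\calL_i+\frac1N\sum_{i\ne j\le k}K^n_{ij}\cdot\nb_{v_i}.
\]
Since $(\rd_s+\calL)\varphi=0$, It\^o's formula and exchangeability give
\[
\rd_s\nu_k=\mathcal A_k^*\nu_k-\sum_{i\le k}\nb_{v_i}\cdot J_i+S,\qquad|J_i|\le\eps\nu_k+2\int|K^n_{i,k+1}|\nu_{k+1}\,dz_{k+1},
\]
where, with $\nu_{N+1}=\nu_{N+2}=0$,
\begin{align*}
|S|\le{}&C|\theta|\eps\int|\nb_v\varphi(z_{k+1})|\nu_{k+1}\,dz_{k+1}+C|\theta|\iint|K^n_{k+1,k+2}||\nb_v\varphi(z_{k+1})|\nu_{k+2}\,dz_{k+1}dz_{k+2}\\
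&+\frac{C|\theta|}{Nr^3}\sum_{i\le k}\int|K^n_{i,k+1}|\nu_{k+1}\,dz_{k+1}+\frac{C\theta^2}{Nr^6}\nu_k .
\end{align*}
The first three terms come from the forces on the particles $j>k$, exerted by the far field, by other such particles, and by the first $k$ particles. The last term is the It\^o correction.

\step{Step II: $L^q$ estimate} Let
\[
M_k=\omega^{\otimes k}\exp\Big(-\frac{\lambda}{N}\sum_{i<j\le k}W^n(x_i-x_j)\Big),\qquad h=\frac{\nu_k}{M_k},\qquad y_k=\nrm{h}_{L^q(M_k)} .
\]
The mutual force cancels in $\mathcal A_k^*M_k$, and $\lambda'W^n\le0$. Hence $\rd_sM_k\ge\mathcal A_k^*M_k$, and
\[
\frac d{ds}\int h^qM_k\le-\sigma q(q-1)\int h^{q-2}|\nb_vh|^2M_k+q(q-1)\sum_i\int h^{q-2}\nb_{v_i}h\cdot J_i+q\int h^{q-1}S .
\]
By the inequalities of Young and H\"older,
\[
\frac{d}{ds}y_k^2\le\frac{q}{2\sigma}\sum_i\nrm{J_i/M_k}_{L^q(M_k)}^2+2y_k\nrm{S/M_k}_{L^q(M_k)} .
\]
Repulsion gives $M_{k+1}\le M_k\,\omega(z_{k+1})$, and $\nrm{K^n}_{L^{q'}}\le Cr\le\eps$. H\"older's inequality in $z_{k+1}$ then yields
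\[
\Big\Vert M_k^{-1}\int|K^n_{i,k+1}|\nu_{k+1}\,dz_{k+1}\Big\Vert_{L^q(M_k)}\le Cr\,y_{k+1}.
\]
The other integrals are estimated in the same way. The numbers $q\eps^2$, $|\theta|/(Nr^3)$ and $\theta^2/(Nr^6)$ tend to zero, so
\[
\frac{d}{ds}y_k^2\le\alpha(s)\big(y_k^2+y_{k+1}^2+y_{k+2}^2\big)+o(1)\,k\,\big(y_k^2+y_{k+1}^2\big),\qquad\alpha=C\big(1+|\theta|\eps\nrm{\nb_v\varphi_s}_{L^{q'}(\omega)}\big).
\]

\step{Step III: Conclusion} On $\Omega_0$, the potential energy appearing in $M_k$ is at most $6k$. Moreover, $e^y\le1+y+y^2$ for $|y|\le1$, and $\brk{f_0,\varphi_0}=\brk{f_t,\psi}$. Therefore $y_k(0)\le CA^ke^{\theta\brk{f_t,\psi}}$ for a constant $A$. Comparison in this finite cooperative system gives
\[
y_k(s)^2\le C(A^2e^s)^k\exp\Big(2\theta\brk{f_t,\psi}+C\int_0^s\alpha\Big).
\]
Take $k=0$ and $\theta=\pm r^{-1}\log^2N$. Since $y_0(t)=\E e^{\theta\brk{\mu_t,\psi}}$, Markov's inequality proves (b).

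With $\theta=0$ we get $y_k\le C_k$. Then $\int h^p\mathbf 1_{h>2C_k}M_k\le(2C_k)^p2^{-q}$, which is negligible. As $M_k\le\omega^{\otimes k}$, this proves (a).
\end{proof}

\begin{lemma}\label{lem:inactive}
If $L$ is large, then with overwhelming probability $\mathsf b_t=K^f\star\mu_t-E$ on $[0,T]\times\R^3$. Consequently, $\sup_{t\le T}\nrm{F_{N,k}-F_k}_{L^1}\le C/N$ for all $k$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:marg} to the components of $\psi(z)=K^f(x_0-x)$. By \eqref{eq:grad} and \eqref{eq:contr}, $\nrm{\nb_v\varphi_s}_{L^{q'}(\omega)}\le C(t-s)\log N$. Also $|E-K^f\star\rho|\le Cr$. Thus, for each $(t,x_0)$, with overwhelming probability
\[
|K^f\star\mu_t(x_0)-E(t,x_0)|\le Cr+C\log N\int_0^t(t-s)\eps(s)\,ds\le Cr+\frac{C}{L^2}\eps(t)\le\frac12\eps(t).
\]
This holds simultaneously on a net of spacing $N^{-5}$ in $[0,T]\times\{|x_0|\le N^2\}$.

All moments of $Z_1$ are bounded. So $\brk{\mu_0,|x|}+\int_0^T\brk{\mu_s,|v|^2}\,ds\le N$ with overwhelming probability. On this event $K^f\star\mu_t(x)$ varies by at most $Cr^{-3}(|x-x'|+\sqrt{N|t-t'|})$ between $(t,x)$ and $(t',x')$. For $|x|\ge N^2$, both fields are $O(N^{-4/5})$. The first claim follows.

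When the projection is inactive, $a_i=\frac1N\sum_{j\ne i}K_\delta(X_i-X_j)$. The second claim follows from pathwise uniqueness, the choice of $\delta$, and the bound on the probability of $\Omega_0^c$.
\end{proof}

\subsection{Centered marginals of high order}
Put $\xi_i=\delta_{Z_i(t)}-f(t)$. For $S\subset\{1,\dots,N\}$, define the function
\[
G_S=\E\bigotimes_{i\in S}\xi_i
\]
of the variables $(z_i)_{i\in S}$. We write $G_\emptyset=1$, $[m]=\{1,\dots,m\}$ and $G_m=G_{[m]}$. Each $G_m$ is a combination of tensor products of $f$ and marginals, so it is dominated.

At time zero, the functions $G_S/f_0^{\otimes S}$ are the components of the Hoeffding decomposition of the normalized indicator of $\Omega_0$. They are orthogonal in $L^2(f_0^{\otimes N})$, and that normalized indicator has variance $O(1/N)$. Hence $\binom Nm\int G_m(0)^2/f_0^{\otimes m}\le C/N$, and
\begin{equation}\label{eq:init}
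\nrm{G_m(0)}_{L^1}+\nrm{G_m(0)}_{L^2}\le CN^{-(m+1)/2},\qquad m\ge1 .
\end{equation}

\begin{lemma}\label{lem:top}
For every fixed $m$, we have $\sup_{t\le T}\nrm{G_m}_{L^1}\le C_mN^{-m/200}$.
\end{lemma}

\begin{proof}
We compare the law of all $N$ particles with a product measure, and then use concentration for $U$-statistics.

\step{Step I: Comparison with a product} Let $\eta_0=N^{-1/50}$ and $\tilde f=f+\eta_0e^{C_2s}\brk z^{-7}$. For large $C_2$ we have $\rd_s\tilde f\ge\calL^*\tilde f$. Put $\varphi=\log\tilde f$ and
\[
\Sigma_t=\int_0^t\sum_i\big(a_i-E(s,X_i)\big)\cdot\nb_v\varphi(s,Z_i)\,ds .
\]
The drift $a_i-E$ depends only on positions. So the density of $\E[e^{\Sigma_t};Z_1\in dz_1,\dots,Z_N\in dz_N]$ solves
\[
\rd_t\nu=\sum_i\Big(\calL_i^*\nu-(a_i-E)\cdot\big(\nb_{v_i}\nu-\nu\,\nb_v\varphi(z_i)\big)\Big).
\]
The product $\tilde f^{\otimes N}$ is a supersolution of this equation. Therefore $\nu\le2\tilde f^{\otimes N}$.

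Let $\mathsf h=(\rd_s+\calL)\varphi$. It\^o's formula and the equation for $f$ give
\[
\frac{\Sigma_t}{N}=\brk{\mu_t-f_t,\varphi_t}-\brk{\mu_0-f_0,\varphi_0}-\int_0^t\brk{\mu_s-f_s,\mathsf h_s}\,ds-\mathcal M_t ,
\]
where $\mathcal M$ is a martingale with quadratic variation at most $C/(N\eta_0^2)$. The functions $\varphi,\mathsf h$ and their gradients are bounded by $C\eta_0^{-3}\brk z$. Cut them off at $|z|\sim\log^2N$, which changes each moment of the terms above negligibly. Lemma \ref{lem:marg}(b) then bounds every $L^p(\PP)$ norm of $\Sigma_t/N$ by $\eta_0^{-3}N^{-1/10+o(1)}=N^{-1/25+o(1)}$. Thus $|\Sigma_t|\le N^{49/50}$ with overwhelming probability.

Let $\hat f=\tilde f/\nrm{\tilde f}_{L^1}$. We conclude that, for every Borel set $\mathcal O$,
\begin{equation}\label{eq:LD}
\PP\big((Z_1,\dots,Z_N)(t)\in\mathcal O\big)\le\negl+e^{CN^{49/50}}\hat f^{\otimes N}(\mathcal O).
\end{equation}

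\step{Step II: Concentration} Define $\hat G_S$ like $G_S$, with $\hat f$ in place of $f$. Let $\psi$ be a symmetric function of $m$ particles with $|\psi|\le1$. By exchangeability, $\brk{\hat G_m,\psi}=\E\,\mathcal U$, where $\mathcal U$ is a normalized $U$-statistic of order $m$. Its kernel is bounded by $2^m$ and is completely degenerate with respect to $\hat f$. For such statistics, Arcones and Gin\'e \cite{AG} proved
\[
\hat f^{\otimes N}(|\mathcal U|\ge y)\le C_m\exp(-c_mNy^{2/m}).
\]
Taking $y=N^{-m/200}$ and using \eqref{eq:LD}, we get $\nrm{\hat G_m}_{L^1}\le CN^{-m/200}$. Finally, $G_m$ is the sum over $S\subset[m]$ of $\hat G_S\otimes(\hat f-f)^{\otimes([m]\setminus S)}$, and $\nrm{\hat f-f}_{L^1}\le C\eta_0$.
\end{proof}

\section{Size of correlations}\label{sec:size}
This section contains the proof of Theorem \ref{thm:size}, together with the bounds on $G_2$ needed for Theorem \ref{thm:landau}.

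\subsection{The hierarchy}
Write $f_i=f(t,z_i)$, $E_i=E(t,x_i)$ and $K_{ij}=K_\delta(x_i-x_j)$. With $*$ a new label, set
\[
\calK_iG_S=\int K_\delta(x_i-x_*)G_{S\cup\{*\}}\,dz_* .
\]
For $i\in S$, put $G_S^i=G_S+f_iG_{S\setminus i}$ and $\calK_iG^i_S=\calK_iG_S+f_i\calK_iG_{S\setminus i}$.

By It\^o's formula,
\begin{equation}\label{eq:hier}
\rd_tG_m=\sum_{i\le m}\calL_i^*G_m-\sum_{i\le m}\nb_{v_i}\cdot\calF_i,\qquad\calF_i=\E\Big[(a_i-E_i)\,\delta_{Z_i}\otimes\bigotimes_{l\in[m]\setminus i}\xi_l\Big].
\end{equation}
Replace $a_i$ by $\frac1N\sum_{j\ne i}K_\delta(X_i-X_j)$, and substitute $\delta_{Z_j}=\xi_j+f$ throughout. With sums over $j\in[m]\setminus i$, this gives
\begin{equation}\label{eq:flux}
\begin{split}
\calF_i={}&\frac{N-m}N\calK_iG^i_{[m]}+\frac1N\sum_jK_{ij}\big(G^i_{[m]}+f_jG^i_{[m]\setminus j}\big)\\
&-\frac mNE_iG^i_{[m]}-\frac1N\sum_jf_j(\calK_i+E_i)G^i_{[m]\setminus j}+e_i .
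\end{split}
\end{equation}
The error $e_i$ accounts for the exceptional event of Lemma \ref{lem:inactive} and for $E-K_\delta\star\rho=O(\delta)$. It is negligible in $L^1$, and $e_i/N$ is dominated. Hence it is also negligible in $L^2$.

\subsection{Morawetz estimate}
Let $\ell_0=e^{-\log^2N}$ and
\[
w_{ij}=\frac{|v_i-v_j|^2}{|x_i-x_j|+\ell_0}\mathbf 1_{|x_i-x_j|\le1}.
\]
Set $\calX_{-1}=0$, $\calX_0=1$, and for $m\ge1$,
\[
\calX_m^2=\sup_{t\le T}\nrm{G_m}_{L^2}^2+\int_0^T\nrm{\nb_vG_m}_{L^2}^2\,dt+\sum_{i\ne j}\int_0^T\!\!\int w_{ij}G_m^2 .
\]
We record three estimates. In each, $L^2_{t,z}$ refers to all the remaining variables.

First, for $i\ne j$,
\begin{equation}\label{eq:M}
\Big\Vert\int\frac{|G_m|}{|x_i-x_j|^2}\,dz_j\Big\Vert_{L^2_{t,z}}\le N^{o(1)}\calX_m+\negl .
\end{equation}
Indeed, domination lets us restrict to $\calB^m$ and to $|x_i-x_j|\ge\ell_0$. On $|x_i-x_j|\le1$ we use the Cauchy--Schwarz inequality with the weight $w_{ij}$, noting that
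\[
\int_{\ell_0\le|x|\le1}\int_{|u|\le2U}|x|^{-3}|u|^{-2}\,du\,dx=N^{o(1)}.
\]
On $|x_i-x_j|\ge1$ the kernel is square integrable.

Second, we have $\ell^{-1/2}\le|u|^2/\ell+|u|^{-2}$. Hardy's inequality in $v_i$ therefore gives
\begin{equation}\label{eq:local}
\nrm{G_m\mathbf 1_{|x_i-x_j|\le\ell}}_{L^2_{t,z}}\le C\ell^{1/4}\calX_m,\qquad\ell_0\le\ell\le1 .
\end{equation}

Third, restrict to $|v_*|\le U$ and use that $K\in L^1+L^2$. For $i\notin S$ and each $t$, Young's inequality gives
\begin{equation}\label{eq:resp}
\nrm{\omega(z_i)\calK_iG_S}_{L^2}\le CU^{3/2}\nrm{G_{|S|+1}}_{L^2}+\negl .
\end{equation}

\begin{lemma}\label{lem:mor}
We have $\calX_1+\calX_2\le N^{-1+o(1)}$, and $\calX_m\le N^{-2+o(1)}$ for $3\le m\le m_0:=1600$.
\end{lemma}

\begin{proof}
Fix $1\le m\le m_0$ and write $G=G_m$.

\step{Step I: The sources} Let $\mathcal A=\sum_i\calL_i+\frac1N\sum_{i\ne j}K_{ij}\cdot\nb_{v_i}$. By \eqref{eq:hier} and \eqref{eq:flux}, $\rd_tG=\mathcal A^*G+\mathcal S$, where
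\[
\mathcal S=-\sum_i\nb_{v_i}\cdot J_i-\frac{N-m}{N}\sum_i\nb_vf_i\cdot\calK_iG_{[m]\setminus i}-\frac1N\sum_{i\ne j}K_{ij}\cdot\nb_{v_i}H_{ij},
\]
\[
H_{ij}=f_iG_{[m]\setminus i}+f_jG_{[m]\setminus j}+f_if_jG_{[m]\setminus\{i,j\}} .
\]
Here $J_i$ consists of $\frac{N-m}{N}\calK_iG_{[m]}$ and the second line of \eqref{eq:flux}. By \eqref{eq:M} and \eqref{eq:resp},
\[
\nrm{J_i}_{L^2_{t,z}}\le\nrm{\calK_iG_{[m]}}_{L^2_{t,z}}+N^{-1+o(1)}(\calX_m+\calX_{m-1}+\calX_{m-2})+\negl .
\]
In each term of $\nb_{v_i}H_{ij}$, one of the variables $z_i,z_j$ appears only through $f$ or $\nb_vf$. Integrating in that variable first and using \eqref{eq:M}, we obtain
\[
\frac1N\int_0^T\!\!\int|K_{ij}||G||\nb_{v_i}H_{ij}|\le N^{-1+o(1)}(\calX_{m-1}+\calX_{m-2})(\calX_m+\negl).
\]
Let $\mathcal E$ be the sum of these integrals, of the $\nrm{J_i}^2_{L^2_{t,z}}$, and of $\nrm{G(0)}_{L^2}^2$.

\step{Step II: Energy and Morawetz multipliers} For a multiplier $\mathfrak m(z_1,\dots,z_m)$,
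\begin{equation}\label{eq:mult}
\frac d{dt}\int\mathfrak mG^2=\int(\mathcal A\mathfrak m+3m\sigma\mathfrak m)G^2-2\sigma\int\mathfrak m|\nb_vG|^2+2\int\mathfrak mG\mathcal S .
\end{equation}
Take first $\mathfrak m=1$. By \eqref{eq:resp}, the middle term of $\mathcal S$ contributes at most $CU^{3/2}\nrm G_{L^2}^2+\negl$. Since $e^{CU^{3/2}}=N^{o(1)}$, Gr\"onwall's lemma gives
\begin{equation}\label{eq:energy}
\sup_t\nrm G_{L^2}^2+\nrm{\nb_vG}^2_{L^2_{t,z}}\le N^{o(1)}\mathcal E+\negl .
\end{equation}

Next let $\gamma(x)=\sum_b\sqrt{b^2+|x|^2}$, summed over dyadic $b\in[\ell_0,1]$. This function is convex, with $|\nb\gamma|\le C\log^2N$, and $\nb^2\gamma\ge c(|x|+\ell_0)^{-1}I$ for $|x|\le1$. Take
\[
\mathfrak m=\chi_U\mathfrak m_0,\qquad\chi_U=\prod_i\chi(v_i/U),\qquad\mathfrak m_0=\sum_{i\ne j}(v_i-v_j)\cdot\nb\gamma(x_i-x_j).
\]
Then $\mathfrak m$ and its first two velocity derivatives are bounded by $N^{o(1)}$. Free transport applied to $\mathfrak m_0$ gives at least $c\sum w_{ij}$. The mutual force gives
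\[
\frac1N\sum_{i\ne l}K_{il}\cdot\sum_j\big(\nb\gamma(x_i-x_j)-\nb\gamma(x_l-x_j)\big)\ge0,
\]
because $K_{il}$ is a nonnegative multiple of $x_i-x_l$ and $\nb\gamma$ is monotone. Consequently,
\[
\mathcal A\mathfrak m\ge c\chi_U\sum_{i\ne j}w_{ij}-N^{o(1)}-N^{o(1)}\sum_{i\ne l}|K_{il}|\mathbf 1_{\max_j|v_j|\ge U}.
\]
By domination, the last term contributes negligibly to \eqref{eq:mult}, and $\int(1-\chi_U)w_{ij}G^2$ is negligible. Integrating \eqref{eq:mult} and using \eqref{eq:energy}, we find $\calX_m^2\le N^{o(1)}\mathcal E+\negl$. We absorb the terms containing $\calX_m$ and use \eqref{eq:init}, which gives
\begin{equation}\label{eq:rec}
\calX_m\le N^{o(1)}\Big(N^{-(m+1)/2}+\nrm{\calK_1G_{[m]}}_{L^2_{t,z}}+\frac{\calX_{m-1}+\calX_{m-2}}N\Big).
\end{equation}

\step{Step III: Closing the hierarchy} For $m<m_0$, the middle term of \eqref{eq:rec} is at most $N^{o(1)}\calX_{m+1}+\negl$, by \eqref{eq:M}. For $m=m_0$ we use H\"older's inequality, domination and Lemma \ref{lem:top}:
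\[
\nrm{\calK_1G_{[m_0]}}_{L^2}\le C\Big\Vert\frac{G_{m_0+1}}{\omega^{\otimes(m_0+1)}}\Big\Vert_{L^4(\omega^{\otimes(m_0+1)})}\le C\nrm{G_{m_0+1}}_{L^1}^{1/4}+\negl\le CN^{-2}.
\]
Let $\bar\calX=\max_{1\le m\le m_0}\calX_m$, which is finite. Downward induction in \eqref{eq:rec} gives $\calX_m\le N^{o(1)}(N^{-2}+\bar\calX/N)$ for $m\ge3$. It then gives $\calX_1+\calX_2\le N^{o(1)}(N^{-1}+\bar\calX/N)$. Hence $\bar\calX\le N^{-1+o(1)}$, and the lemma follows.
\end{proof}

\subsection{The two-particle equation}
Restricting to $\calB^m$ turns $L^2$ bounds into $L^1$ bounds. With Lemma \ref{lem:top} for $m>m_0$, we get, uniformly in $t$,
\begin{equation}\label{eq:L1}
\nrm{G_1}_{L^1}+\nrm{G_2}_{L^1}\le N^{-1+o(1)},\qquad\nrm{G_m}_{L^1}\le N^{-2+o(1)}\quad(m\ge3).
\end{equation}
We have $F_2-f_1f_2=G_2+f_1G_{\{2\}}+f_2G_{\{1\}}$. So \eqref{eq:M} gives, for every time interval $I\subset[0,T]$,
\begin{equation}\label{eq:pair}
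\int_I\int\frac{|G_2|+|F_2-f_1f_2|}{|x_1-x_2|^2}\le N^{-1+o(1)}|I|^{1/2}+\negl .
\end{equation}

For $m=2$, formula \eqref{eq:flux} reads
\begin{equation}\label{eq:flux2}
\calF_1=\frac1NK_{12}F_2+f_1\calK_1G_{\{2\}}+\calR_1,
\end{equation}
and symmetrically for $\calF_2$. Up to an error that is negligible in $L^1$, we have $\calR_i=\calR_i'+\calR_i''$, where
\begin{equation}\label{eq:R}
|\calR_i'|\le\frac CN\omega^{\otimes2},\qquad\operatorname{supp}\calR_i''\subset\calB^2,\qquad\sup_t\nrm{\calR_i''}_{L^1\cap L^2}\le N^{-5/4}.
\end{equation}
To see this, note that apart from $e_i$ the remainder is $\calK_iG_{[2]}$ plus $1/N$ times a dominated function. For $p=3.1$, domination gives $\nrm{G_3}_{L^p}^p\le C\nrm{G_3}^2_{L^2}+\negl$. Hence $\nrm{G_3}_{L^p}\le N^{-1.29}$. Since $K\in L^{p'}_{\rm loc}$, H\"older's inequality on the box gives the bound on $\calR_i''$.

\begin{lemma}\label{lem:G2}
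We have $\sup_{t\le T}\nrm{G_2}_{L^1}\le C/N$.
\end{lemma}

\begin{proof}
By \eqref{eq:flux2}, \eqref{eq:R} and domination of $F_2$, we have $\nrm{\calF_i}_{L^1}\le C/N+C\nrm{G_2}_{L^1}$. Test \eqref{eq:hier} with $P_{s,t}^{\otimes2}\psi$, where $|\psi|\le1$. By \eqref{eq:bismut} and \eqref{eq:init},
\[
\nrm{G_2(t)}_{L^1}\le\frac CN+C\int_0^t(t-s)^{-1/2}\nrm{G_2(s)}_{L^1}\,ds .
\]
The singular Gr\"onwall lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
By Lemma \ref{lem:inactive}, we may replace $F_{N,k}$ by $F_k$. We have
\[
F_k=\sum_{S\subset[k]}G_S\otimes f^{\otimes([k]\setminus S)},\qquad F_k-F_1^{\otimes k}=\sum_{|S|\ge2}\big(G_S-G_1^{\otimes S}\big)\otimes f^{\otimes([k]\setminus S)}.
\]
Both estimates follow from \eqref{eq:L1} and Lemma \ref{lem:G2}.
\end{proof}

\section{The Landau operator}\label{sec:landau}
We now prove Theorem \ref{thm:landau}. All estimates are uniform in $t\le T$ and $\nrm\psi_{C^3_b}\le1$. For a pair of particles, we write $x=x_1-x_2$ and $u=v_1-v_2$.

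\subsection{Reduction to the pair correlation}
Let $\varphi$ solve the adjoint of the homogeneous equation in \eqref{eq:g}, with $\varphi(t)=\psi$:
\[
(\rd_s+\calL)\varphi(s,z_1)=\int K(x_2-x_1)\cdot\nb_vf(s,z_2)\,\varphi(s,z_2)\,dz_2 .
\]
By \eqref{eq:reg}, the right side is a bounded operator on $C^3_b$. So $\varphi$ is bounded in $C^3_b$. Put
\[
\sfA=(\nb_{v_1}-\nb_{v_2})(f_1f_2),\qquad\sfB=\nb_v\varphi(z_1)-\nb_v\varphi(z_2).
\]
The weak form of \eqref{eq:Q} gives
\begin{equation}\label{eq:target}
\brk{g(t),\psi}=\int_0^t\brk{Q(f,f),\varphi}\,ds=-\pi\int_0^t\!\!\int\Big(\sfA\cdot\frac{\Pi(u)}{|u|}\sfB\Big)\Big|_{x_1=x_2}\,dx_2\,dv_1\,dv_2\,ds .
\end{equation}

For a vector-valued kernel $k$, define
\[
I[k]=\frac12\int_0^t\brk{G_2,k(x)\cdot\sfB}\,ds .
\]
Test \eqref{eq:hier}--\eqref{eq:flux} for $m=1$ with $\varphi$. Using \eqref{eq:init}, domination and the symmetry of $G_2$, we get
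\begin{equation}\label{eq:red}
\brk{G_1(t),\psi}=I[K]+O(1/N).
\end{equation}

To evaluate $I[K]$ we test the two-particle equation with functions $\Psi$ that vanish at time $t$. By \eqref{eq:flux2},
\begin{equation}\label{eq:dual}
-\int_0^t\brk{G_2,(\rd_s+\calL_1+\calL_2)\Psi}\,ds=T_1+T_2+T_3+T_4,
\end{equation}
where
\begin{align*}
T_1&=-\frac1N\int_0^t\brk{K_{12}\cdot\sfA,\Psi}\,ds,\\
T_2&=\frac1N\int_0^t\brk{F_2-f_1f_2,\ K_{12}\cdot(\nb_{v_1}-\nb_{v_2})\Psi}\,ds,\\
T_3&=-\int_0^t\brk{\nb_vf_1\cdot\calK_1G_{\{2\}}+\nb_vf_2\cdot\calK_2G_{\{1\}},\Psi}\,ds,\\
T_4&=\brk{G_2(0),\Psi(0)}+\sum_{i=1,2}\int_0^t\brk{\calR_i,\nb_{v_i}\Psi}\,ds .
\end{align*}

Let $K^{(b)}=e^{b^2\Delta}K$. Fix $0<\eta<1/20$, and choose dyadic numbers $b_-\sim1/N$ and $b_+\sim N^{-\eta}$. Decompose
\begin{equation}\label{eq:split}
K=\big(K-K^{(b_-)}\big)+\sum_{b_-\le b<b_+}k_b+K^{(b_+)},\qquad k_b=K^{(b)}-K^{(2b)},
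\end{equation}
where $b$ runs over dyadic numbers. The first kernel is bounded by $C|x|^{-2}$ and has $L^1$ norm $O(1/N)$. By domination,
\begin{equation}\label{eq:core}
I[K-K^{(b_-)}]=O(1/N).
\end{equation}
Below, constants $C$ do not depend on $\eta$, while $o(\cdot)$ refers to $N\to\infty$ with $\eta$ fixed.

\subsection{Large scales}
\begin{lemma}\label{lem:large}
We have $|I[K^{(b_+)}]|\le(C\eta+o(1))\frac{\log N}{N}$.
\end{lemma}

\begin{proof}
Write $b=b_+$ and $\phi=\frac12K^{(b)}\cdot\sfB$. Take $\Psi(s)=\int_s^tP^{\otimes2}_{s,s'}\phi(s')\,ds'$, so that the left side of \eqref{eq:dual} is $I[K^{(b)}]$.

We have $\nrm\Psi_{W^{1,\infty}}\le Cb^{-3}$. By \eqref{eq:grad} and \eqref{eq:contr}, we also have $\int|\nb\Psi|\,\omega^{\otimes2}\le C\log(1/b)$. It follows from \eqref{eq:pair}, \eqref{eq:R} and \eqref{eq:init} that
\[
|T_2|+|T_4|\le\frac{C\log(1/b)}{N}+CN^{-5/4+3\eta}.
\]

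By Lemma \ref{lem:G2} and symmetry,
\[
|T_1|+|T_3|\le\frac CN\sup_{s,y,z_2}\int\frac{e^{-c|v_1|}}{|x_1-y|^2}|\Psi(s,z_1,z_2)|\,dz_1 .
\]
Put $\tau=s'-s$. By \eqref{eq:gauss},
\[
\int e^{-c|v_1|}p_{s,s'}(z_1;x')\,dv_1\le C\tau^{-3}e^{-c|x'-x_1|/\tau}.
\]
The integral of this against $|x_1-y|^{-2}dx_1$ is at most $C(\tau+|x'-y|)^{-2}$. Under $P^{\otimes2}$ the two particles are independent, so we may condition on the position $y'$ of the second one at time $s'$. The supremum above is therefore at most
\[
C\int_0^T\sup_{y,y'}\int\frac{dx'}{(\tau+|x'-y|)^2(b+|x'-y'|)^2}\,d\tau\le C\int_0^T\frac{d\tau}{\tau+b}\le C\log(1/b).\qedhere
\]
\end{proof}

\subsection{Intermediate scales}
Fix $b_-\le b<b_+$. For these scales we use an explicit test function. Let
\[
k_{b,\tau}=e^{\frac23\sigma\tau^3\Delta}k_b,\qquad\Theta_b(x,u)=\int_0^\infty k_{b,\tau}(x+\tau u)\,d\tau .
\]
Then
\begin{equation}\label{eq:Theta}
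(u\cdot\nb_x+2\sigma\Delta_u)\Theta_b=-k_b .
\end{equation}
Since $\Delta K=4\pi\nb\delta_0$, the function $k_{b,\tau}$ is an integral of gradients of heat kernels over a time interval of length $3b^2$. Put $\varrho=b+\tau^{3/2}$ and $y=x+\tau u$. For $j\le2$ we then have
\begin{equation}\label{eq:kb}
(1+|y|/\varrho)\,|\nb^jk_{b,\tau}(y)|\le C\varrho^{-j}\,\mathsf e_\tau,\qquad\mathsf e_\tau:=b^2\varrho^{-4}e^{-|y|/\varrho}.
\end{equation}

\begin{lemma}\label{lem:Theta}
Define
\[
\Gamma=\int_0^\infty\Big(1+\frac\tau\varrho\Big)\mathsf e_\tau\,d\tau,\qquad\mathcal W_\tau=\frac1{|x|^2}\Big(1+\frac{\tau}{|x|+\varrho}\Big)\mathsf e_\tau .
\]
\begin{itemize}
\item[(a)] We have $|\Theta_b|+|\nb_u\Theta_b|\le C\Gamma\le Cb^{-2}$. Moreover, $\int\Gamma\,dx\le Cb^{4/3}$ and $\nrm\Gamma_{L^2(\calB^2)}\le N^{o(1)}$.
\item[(b)] We have $\int_0^T\!\int\brk{v_1}\brk{v_2}\,\Gamma\,|G_2|\le b^{1/16}N^{-1+o(1)}$.
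\item[(c)] We have $|x|^{-2}|\Theta_b|+|K_{12}\cdot\nb_u\Theta_b|\le C\int_0^\infty\mathcal W_\tau\,d\tau$. For every $c>0$ there is $C$ such that
\[
\iint\mathcal W_\tau\,e^{-c|u|}\,dx\,du\le\frac{Cb\log(2+\tau/b)}{(\tau+b)^2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The pointwise bounds follow from \eqref{eq:kb}. Next,
\[
\int\Gamma\,dx\le C\int_0^\infty(1+\tau/\varrho)\,b^2\varrho^{-1}\,d\tau\le Cb^{4/3}.
\]
Split the $\tau$-axis into $[0,b^{2/3}]$ and dyadic intervals beyond it. On each piece $\varrho$ is essentially constant, and $\int e^{-|x+\tau u|/\varrho}d\tau\le C\varrho/|u|$. Summing gives $\Gamma\le Cb^{-4/3}/|u|$. Hence $\int\Gamma^2dx\le C/|u|$, which is locally integrable in $u$.

(b) By domination we may restrict to $\calB^2$. The part of $\Gamma$ with $\tau\ge b^{1/3}$ has $x$-integral $O(b^{5/3})$. Its $L^2(\calB^2)$ norm is therefore at most $b^{1/6}N^{o(1)}$. The part with $\tau\le b^{1/3}$ is negligible on $\calB^2\cap\{|x|\ge b^{1/4}\}$, because $b\le CN^{-\eta}$. On $\{|x|\le b^{1/4}\}$ we use (a) and \eqref{eq:local}. Lemma \ref{lem:mor} completes the estimate.

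(c) We use that the force is radial. By the definition of $k_{b,\tau}$,
\[
x\cdot\nb_u\big[k_{b,\tau}(y)\big]=\tau\,y\cdot\nb k_{b,\tau}(y)-\tau^2\frac{d}{d\tau}\big[k_{b,\tau}(y)\big]+2\sigma\tau^4\Delta k_{b,\tau}(y).
\]
Multiply by $\chi(\varrho/|x|)$ and integrate by parts in $\tau$. The $\tau$-derivative of this cutoff is $O(1/\tau)$, and $\tau^3\le\varrho^2$. So all the resulting integrands are bounded by $C\tau\mathsf e_\tau\mathbf 1_{\varrho\le2|x|}$. In the complementary part we have $\varrho\ge|x|$, and there we use $|\nb_u[k_{b,\tau}(y)]|\le C\tau\mathsf e_\tau/\varrho$. This proves the pointwise bound.

For the integral, note that
\[
\int e^{-c|u|}e^{-|x+\tau u|/\varrho}\,du\le C\Big(\frac{\varrho}{\tau+\varrho}\Big)^3e^{-c'|x|/(\tau+\varrho)},
\]
\[
\int\frac1{|x|^2}\Big(1+\frac\tau{|x|+\varrho}\Big)e^{-c'|x|/(\tau+\varrho)}\,dx\le C(\tau+\varrho)\log(2+\tau/\varrho).
\]
Since $\varrho\ge b$, the claim follows.
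\end{proof}

\begin{lemma}\label{lem:mid}
We have
\[
\Big|\sum_{b_-\le b<b_+}I[k_b]-\frac{\log N}{N}\brk{g(t),\psi}\Big|\le(C\eta+o(1))\frac{\log N}{N}.
\]
\end{lemma}

\begin{proof}
Let $\tau_0=N^{-\eta/100}$. Choose a cutoff $0\le\zeta(s)\le1$ that vanishes at $0$ and $t$, equals $1$ on $[\tau_0,t-\tau_0]$, and satisfies $|\zeta'|\le C/\tau_0$. If $t\le2\tau_0$, take $\zeta=0$. By \eqref{eq:pair}, inserting $\zeta$ in the time integral changes $\sum_bI[k_b]$ by $o(1/N)$. We apply \eqref{eq:dual} with
\[
\Psi=\tfrac12\zeta\,\sfB\cdot\Theta_b .
\]
There are $O(\log N)$ values of $b$, so errors of size $O(N^{-1-c\eta})$ for each $b$ can be ignored.

\step{Step I: The left side, $T_3$ and $T_4$} On functions of $(x,u)$, the operator $\calL_1+\calL_2$ acts as
\[
u\cdot\nb_x+2\sigma\Delta_u+(E_1-E_2-\sigma u)\cdot\nb_u .
\]
Hence \eqref{eq:Theta} gives
\[
\big|(\rd_s+\calL_1+\calL_2)\Ps i+\tfrac12\zeta\,k_b\cdot\sfB\big|\le C\tau_0^{-1}\brk{v_1}\brk{v_2}\Gamma .
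\]
By Lemma \ref{lem:Theta}(b), the left side of \eqref{eq:dual} equals $\frac12\int_0^t\zeta\brk{G_2,k_b\cdot\sfB}\,ds+O(N^{-1-\eta/20})$.

By \eqref{eq:R} and Lemma \ref{lem:Theta}(a), $|T_4|\le Cb/N+N^{-5/4+o(1)}$.

In $T_3$, split the kernel of $\calK_i$ at the radius $b^{1/4}$. The inner part has $L^1$ norm $O(b^{1/4})$. As in \eqref{eq:resp}, it contributes at most
\[
b^{1/4}N^{o(1)}\calX_2\nrm{\Gamma}_{L^2(\calB^2)}+\negl\le b^{1/4}N^{-1+o(1)}.
\]
The outer part is bounded by $b^{-1/2}$. It contributes at most $Cb^{-1/2}b^{4/3}\sup_s\nrm{G_2}_{L^1}\le Cb^{1/2}/N$.

\step{Step II: Nonlinear scattering, the term $T_2$} By Lemma \ref{lem:Theta}(c),
\[
|T_2|\le\frac CN\int_0^t\!\!\int|F_2-f_1f_2|\int_0^\infty\mathcal W_\tau\,d\tau .
\]
Domination and the integral bound in (c) give $|T_2|\le C/N$ for every $b$. We use this for the $O(\eta\log N)$ scales $b\le N^{-1+\eta}$.

For $b\ge N^{-1+\eta}$, let $R=N^{\eta/4}$. The same argument bounds the part $\tau\ge Rb$ by $C(\log R)/(RN)$. For the remaining part,
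\[
\int_0^{Rb}\mathcal W_\tau\,d\tau\le\frac{CR^2}{b|x|^2}.
\]
By \eqref{eq:pair}, it contributes at most $R^2b^{-1}N^{-2+o(1)}\le N^{-1-\eta/2+o(1)}$. Altogether,
\[
\sum_b|T_2|\le(C\eta+o(1))\frac{\log N}{N}.
\]

\step{Step III: The main term $T_1$} We have
\[
T_1=-\frac1{2N}\int_0^t\zeta\int(K_{12}\cdot\sfA)(\sfB\cdot\Theta_b)\,dz_1dz_2\,ds .
\]
Replacing $K_\delta$ by $K$ causes a negligible error. Next we replace $\sfA\otimes\sfB$ by its value at $x_1=x_2$. The resulting error is at most $\frac CN\iint|x|^{-1}|\Theta_b|e^{-c|u|}\,dx\,du$. We have $|x|^{-1}\le b^{1/2}|x|^{-2}+b^{-1/2}$, so by Lemma \ref{lem:Theta} this error is $O(b^{1/2}/N)$. Therefore
\[
T_1=-\frac1{2N}\int_0^t\zeta\int\mathsf M(s,u):\Big(\int K\otimes\Theta_b\,dx\Big)du\,ds+O\Big(\frac{b^{1/2}}N\Big),\qquad\mathsf M=\int\sfA\otimes\sfB\big|_{x_1=x_2}\,dx_2\,dv_2 .
\]

Now $\widehat K(\xi)=-4\pi i\xi/|\xi|^2$. Use Plancherel's theorem and rescale $\xi\mapsto\xi/b$, $\tau\mapsto b\tau$. This gives
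\[
\int K\otimes\Theta_b\,dx=\frac2\pi\int_0^\infty\!\!\int\frac{\xi\otimes\xi}{|\xi|^4}\big(e^{-|\xi|^2}-e^{-4|\xi|^2}\big)\cos(\tau\xi\cdot u)\,e^{-\frac23\sigma b|\xi|^2\tau^3}\,d\xi\,d\tau .
\]
The function $\mathsf M$ has two integrable derivatives in $u$, so $|\int\mathsf M\cos(\tau\xi\cdot u)\,du|\le C\brk{\tau\xi}^{-2}$. After integration against $\mathsf M$, dominated convergence lets us drop the last exponential as $b\to0$. The convergence is uniform in $s$ and $\psi$.

Finally, $\int_0^\infty\cos(\tau\xi\cdot u)\,d\tau=\pi\delta_0(\xi\cdot u)$. Using polar coordinates in the plane $u^\perp$, we find that the limit kernel is
\[
\frac{2\pi\,\Pi(u)}{|u|}\int_0^\infty\frac{e^{-\ell^2}-e^{-4\ell^2}}{\ell}\,d\ell=2\pi\log2\ \frac{\Pi(u)}{|u|}.
\]
Comparing with \eqref{eq:target}, we obtain
\[
T_1=\frac{\log2}{N}\big(\brk{g(t),\psi}+o(1)\big),\qquad\text{uniformly for }b<b_+ .
\]
The number of scales is $(1-\eta)\frac{\log N}{\log2}+O(1)$. Summing over them proves the lemma.
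\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:landau}]
By Lemma \ref{lem:inactive}, $F_{N,1}-f=G_1+O(1/N)$ in $L^1$. Combine \eqref{eq:red}, \eqref{eq:split} and \eqref{eq:core} with Lemmas \ref{lem:large} and \ref{lem:mid}. This gives
\[
\limsup_{N\to\infty}\ \sup_{t,\psi}\Big|\frac N{\log N}\brk{F_{N,1}(t)-f(t),\psi}-\brk{g(t),\psi}\Big|\le C\eta .
\]
The constant $C$ does not depend on $\eta$, and we let $\eta\to0$.
\end{proof}

\end{document}
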